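\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\wt}{\widetilde}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Universality of General $\beta$-Ensembles to All Orders in $1/N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For any $\beta>0$ and any regular one-cut analytic potential, we prove that the locally averaged bulk gap distribution of the $\beta$-ensemble has a complete expansion in powers of $1/N$, in total variation. Every term is a differential operator applied to the $\mathrm{Sine}_\beta$ gap law. For the gaps at a single index, suitably unfolded, the first correction has order $N^{-2}$, and we compute it.
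\end{abstract}

\section{Introduction}

Bulk universality is the principle that the spacings between the eigenvalues of a large random matrix remember nothing of the model except one parameter $\beta$. Its natural setting is the log-gas
\begin{equation}\label{eq:mu}
\mu^{(N)}(\rd\lambda)=\frac1{Z_N}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{k=1}^Ne^{-N\beta V(\lambda_k)/2}\rd\lambda,\qquad \lambda_1<\dots<\lambda_N,
\end{equation}
which is an eigenvalue distribution of an invariant ensemble for $\beta=1,2,4$ and makes sense for all $\beta>0$.

For quadratic $V$ the local limit is the $\mathrm{Sine}_\beta$ process of Valk\'o and Vir\'ag \cite{VV}. Bourgade, Erd\H os and Yau \cite{BEY1} proved that for convex analytic $V$ the gap distribution, averaged over $N^k$ consecutive indices, has the same limit as in the quadratic case. They later removed convexity and analyticity \cite{BEY2,BEY3}. Erd\H os and Yau \cite{EY} treated a single gap for $\beta\ge1$. Shcherbina \cite{Sh2} and Bekerman, Figalli and Guionnet \cite{BFG} introduced changes of variables into the problem. The latter paper compares single gaps for all $\beta>0$, with error $N^{-1/2}(\log N)^2$ for Lipschitz test functions; see \cite{Be} for several cuts. Recently $\mathrm{Sine}_\beta$ has been characterized through loop equations \cite{BH} and through the DLR equations \cite{As}.

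These works concern the leading order. The corrections have been studied through exact formulas. For $\beta=2$ the Riemann--Hilbert method expands the correlation kernel to all orders \cite{DKMVZ}. For the circular unitary ensemble the $N^{-2}$ correction to the spacing distribution was used in \cite{BBLM} to describe the zeros of the zeta function at finite height. Forrester and Shen \cite{FS} found, for the circular ensembles with $\beta=1,2,4$, that this correction is a second derivative of the limit, and gave evidence that such relations persist for general $\beta$.

In this paper we show that universality holds at every order, for every $\beta>0$. The coefficient of $N^{-k}$ in the gap distribution lies in a finite dimensional space that does not depend on $V$. This space consists of derivatives of the $\mathrm{Sine}_\beta$ gap law along polynomial changes of the coordinate. There are three steps.

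\medskip\noindent
{\it Step 1. A boundary condition acts as a change of coordinate.} As in \cite{BEY1}, we fix all particles outside a block of length $R$. In the middle of the block, the conditional measure is within $R^{-c}$ in total variation of a smooth deformation of one fixed measure. The deformation solves a Dirichlet problem for the half-Laplacian. The proof uses a barrier and the FKG inequality.

\medskip\noindent
{\it Step 2. Iteration.} We construct a linear map on observables that slightly enlarges their range and preserves their expectation under all the gases considered here. By Step 1 it gains a fixed power of $N$ on any observable annihilated by finitely many derivatives of the reference measure. The enlargement can be an arbitrarily small power of $N$, so the gain can be repeated as often as we wish. This scheme is modelled on large scale regularity in homogenization \cite{AL}.

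\medskip\noindent
{\it Step 3. The coefficients.} Step 2 leaves finitely many unknown numbers. They can be read off from moments of mesoscopic linear statistics, which the loop equations \cite{Jo,APS,BG} expand to all orders.

\section{Statement of the main result}

Fix $\beta>0$. Let $V$ be real analytic, with $\inf V''>-\infty$ and $V(x)\ge(2+c)\log|x|$ for large $|x|$. We assume that $V$ is regular and one-cut. This means that the equilibrium density $\rho$ is $\sqrt{(x-A)(B-x)}$ times a positive function on $[A,B]$, and that $V(x)-2\int\log|x-y|\rho(y)\rd y$ is minimal only on $[A,B]$. The potentials of \cite{BEY1} have these properties. Let $F(x)=\int_{-\infty}^x\rho$ and fix a compact interval $J\subset(A,B)$.

Normalize $\mathrm{Sine}_\beta$ to have intensity one. Under its Palm measure let $0<X_1<X_2<\cdots$ be the points to the right of the origin, and let $\Pi$ be the law of $(X_1,\dots,X_K)$. The polynomial map
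\[
\Psi_u(a)=a+\sum_{l\ge1}u_la^l
\]
acts on vectors coordinatewise. For a multi-index $\alpha=(\alpha_1,\alpha_2,\dots)$ and $\Phi\in C_c^\infty(\R^K)$ set
\[
|\alpha|=\sum_l l\alpha_l,\qquad \Pi_\alpha(\Phi)=\partial_u^\alpha\,\Pi(\Phi\circ\Psi_u)\big|_{u=0}.
\]
By Lemma \ref{lem:limit}, $\Pi_\alpha$ is a signed measure with total variation $\|\Pi_\alpha\|\le C_{\alpha,\e}K^{|\alpha|+\e}$. We write $\Pi'$ and $\Pi''$ for the first two derivatives in $u_1$. For $K=1$ and $\Pi=p(s)\rd s$ they are $-(sp)'$ and $(s^2p)''$.

\begin{theorem}\label{thm:main}
There are continuous functions $a_{k,\alpha}$ on $(A,B)$, $|\alpha|\le k$, depending only on $V$ and $\beta$, with $a_{0,0}=1$, such that the following holds. Fix $d\ge0$ and $\delta,\e>0$. Let $1\le K\le N^{1-\delta}$ and $N^{-1+\delta}\le\ell\le1$. Let $\omega$ be supported in a subinterval of $J$ of length at most $\ell$, with $|\omega^{(l)}|\le C_l\ell^{-l}$ for all $l$. Put
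\[
X^{(i)}=\big(NF(\lambda_{i+j})-NF(\lambda_i)\big)_{1\le j\le K}.
\]
Then for all measurable $\Phi:\R^K\to[-1,1]$,
\[
\bigg|\frac1N\,\E\sum_{i\le N-K}\omega(\lambda_i)\Phi(X^{(i)})-\sum_{k=0}^d\frac1{N^k}\sum_{|\alpha|\le k}\Pi_\alpha(\Phi)\int\omega\,a_{k,\alpha}\,\rho\,\bigg|\le C\ell N^\e\Big(\frac KN\Big)^{d+1}.
\]
\end{theorem}

Our second result needs no averaging and is explicit. For $f\in C_c^\infty((A,B))$ one has $\E\sum f(\lambda_j)-N\int f\rho\to\int f\rho_1$, with $\rho_1$ smooth on $(A,B)$ \cite{Jo,Sh1}. Let $F_1$ be a bounded smooth function with $F_1'=\rho_1$ near $J$, and let $F_N=F+F_1/N$. Define $\vartheta(t)\in(0,\pi)$ by $F^{-1}(t)=\frac{A+B}2-\frac{B-A}2\cos\vartheta(t)$, and set
\begin{equation}\label{eq:sigma}
\sigma=\frac1{2\pi^2}\bigg[\frac{\vartheta'''}{\vartheta'}-\frac32\Big(\frac{\vartheta''}{\vartheta'}\Big)^2+\frac{\vartheta'^2}2\Big(1+\frac3{\sin^2\vartheta}\Big)\bigg].
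\end{equation}

\begin{theorem}\label{thm:single}
Fix $\delta,\e>0$. Let $i/N\in F(J)$ and $1\le K\le N^{1-\delta}$. Let $P_{N,i}$ be the law of
\[
\bigg(\frac{F_N(\lambda_{i+j})-F_N(\lambda_i)}{\E[F_N(\lambda_{i+1})-F_N(\lambda_i)]}\bigg)_{1\le j\le K}.
\]
Then
\[
\Big\|P_{N,i}-\Pi+\frac{\sigma(i/N)}{6\beta N^2}\,\Pi''\Big\|\le CN^\e\Big(\frac KN\Big)^3.
\]
\end{theorem}

\noindent{\it Remark.} We have $\Pi''\ne0$, because the second moment of $X_1$ is quadratic under dilations. So for fixed $K$ the distance from $P_{N,i}$ to $\Pi$ is exactly of order $N^{-2}$ wherever $\sigma\neq0$. For $V=x^2/2$ one finds $\sigma(F(E))=(32+3E^2)/(4-E^2)^3>0$. At a single index, Theorem \ref{thm:comp} gives a comparison with the circular ensemble to all orders, but we expand its coefficients only to the order shown here.

\medskip
The circular ensemble has density proportional to $\prod_{i<j}|\sin\pi(\lambda_i-\lambda_j)|^\beta$ on $(\R/\Z)^N$. Let $\Pi^{(N)}$ be the law of $N$ times the distances from a uniformly chosen point to the next $K$ points. The same proofs give the second derivative relation of \cite{FS} for all $\beta$.

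\begin{corollary}\label{cor:circ}
For $K\le N^{1-\delta}$, the measure $\Pi^{(N)}$ has an expansion $\sum_{k\le d}N^{-k}\sum_{|\alpha|\le k}a_{k,\alpha}\Pi_\alpha$, with constant coefficients and with error $O(N^\e(K/N)^{d+1})$ in total variation. It begins with
\[
\Pi^{(N)}=\Pi-\frac1{6\beta N^2}\Pi''+O\big(N^\e(K/N)^3\big).
\]
\end{corollary}

Section \ref{sec:apriori} collects a priori estimates. Steps 1, 2 and 3 occupy Sections \ref{sec:local}, \ref{sec:comp} and \ref{sec:coef}.

\section{Particle locations and linear statistics}\label{sec:apriori}

\subsection{Initial estimates}

A quantity is {\it negligible} if it is $O(N^{-D})$ for every $D$. Let $M=N^{\e_0}$, where $\e_0>0$ is chosen after all the other exponents. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le M^CY$ for large $N$ outside an event of negligible probability, with $C$ independent of $\e_0$. A configuration is {\it rigid} if $x_j-j\prec1$ for the indices under consideration. For such a configuration, summation by parts gives
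\begin{equation}\label{eq:riemann}
\sum_jf(x_j)-\int f\prec\int|f'|.
\end{equation}
We will refer to the Landau--Kolmogorov inequality as {\it interpolation}: if a function on a unit cube is bounded by $\epsilon$, and its derivatives up to order $2q$ are bounded by $1$, then its derivatives up to order $q$ are $O(\epsilon^{1/2})$.

The rigidity theorem \cite[Theorem 2.4]{BEY3} holds for all $\beta>0$. It states that for every $\e>0$, with probability at least $1-e^{-N^c}$, one has $|\lambda_k-F^{-1}(k/N)|\le N^{-2/3+\e}\min(k,N+1-k)^{-1/3}$. Hence, for every $\e>0$, outside a negligible event,
\begin{equation}\label{eq:rig}
\sup_E\big|\#\{j:\lambda_j\le E\}-NF(E)\big|\le N^\e.
\end{equation}
It also allows us to condition, once and for all, on all particles lying in a small fixed neighbourhood of $[A,B]$.

The bound \eqref{eq:rig} holds for the circular ensemble too, with $\rho=1$. There the centred counting function is an increment of $\pi^{-1}\operatorname{Im}\log Z$, where $Z$ is the characteristic polynomial. Selberg's integral gives, as in \cite{KeS},
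\[
\E e^{\pm\operatorname{Im}\log Z}=\prod_{j=0}^{N-1}\frac{\Gamma(1+\beta j/2)^2}{|\Gamma(1+\beta j/2+\ii/2)|^2}\le CN^C,
\]
and a union bound over a grid concludes.

\subsection{Expansion of moments}

Let $L(f)=\sum f(\lambda_j)-N\int f\rho$. The next lemma is the usual loop equation expansion \cite{Jo,APS,BG}, with the dependence on the scale recorded.

\begin{lemma}\label{lem:mom}
Consider \eqref{eq:mu} or the circular ensemble. Let $f_1,\dots,f_q$ be supported in an interval of length $\ell\ge1/N$ in a fixed compact part of the bulk, with $|f_s^{(l)}|\le C_l\ell^{-l}$. For every $D$,
\[
\E\prod_{s=1}^qL(f_s)=\sum_{k<D}N^{-k}\mathcal M_k(f_1,\dots,f_q)+O_\prec\big((N\ell)^{-D}\big).
\]
The $\mathcal M_k$ are continuous multilinear forms independent of $N$, and $\mathcal M_k(f_1,\dots,f_q)=O(\ell^{-k})$.
\end{lemma}

\begin{proof}
Let $m(z)=\int\rho(a)(a-z)^{-1}\rd a$, $S(z)=L((\cdot-z)^{-1})$ and $\Sigma=S+Nm$. We use points $z$ of a fixed complex neighbourhood of $[A,B]$ that either are at a fixed distance from $[A,B]$, or lie over a compact part of the bulk with $|\operatorname{Im}z|\ge\varrho\geq 1/N$. By \eqref{eq:rig}, $S(z)\prec1/\varrho$.

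Let $G$ be a product of $q-1$ factors $S(w)$. Integrate by parts along $\partial=\sum_j(\lambda_j-z)^{-1}\partial_j$, cut off outside a neighbourhood of $[A,B]$. Up to a negligible error,
\[
(2m+V')\,\E[SG]+b=H:=-\E\Big[\Big(\frac{S^2}N+\Big(\frac2\beta-1\Big)\Big(m'+\frac{S'}N\Big)\Big)G\Big]+\frac2{\beta N}\E\,\partial G.
\]
Here $b(z)$ is analytic near $[A,B]$, and $\partial S(w)=-\partial_w\frac{\Sigma(z)-\Sigma(w)}{z-w}$. By regularity, $2m+V'=h(z)\sqrt{(z-A)(z-B)}$, with $h$ analytic and nonzero near $[A,B]$. Since $S(z)=O(z^{-2})$ at infinity, Cauchy's formula on a contour around $[A,B]$ and $z$ removes $b$:
\[
\sqrt{(z-A)(z-B)}\;\E[S(z)G]=\frac{H(z)}{h(z)}-\frac1{2\pi\ii}\oint\frac{H(w)\rd w}{h(w)(w-z)}.
\]
On the circle, replace each kernel $1/a$ by $\pi\cot\pi a$. The first identity then holds with $m=\pm\ii\pi$ and $V=b=0$, and we simply divide by $2m$.

Multiply each moment of order $q$ by $\varrho^q$. We have expressed such a moment through those of orders $q-1$ and $q-2$, plus $(N\varrho)^{-1}$ times those of orders at most $q+1$. The linear operations involved do not depend on $N$. They are bounded by Cauchy's estimates, if the domain is slightly enlarged at each use. Finitely many substitutions give an expansion of $\E\prod S(z_s)$ in powers of $1/N$, with $k$-th coefficient $O(\varrho^{-q-k})$ and remainder $O_\prec(\varrho^{-q}(N\varrho)^{-D})$. The bound on the remainder is trivial for $\varrho<1/N$.

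Finally $L(f)=\pi^{-1}\int\bar\partial\wt f(z)S(z)\rd^2z$. The almost analytic extension $\wt f$ can be supported in a square of side $2\ell$, with $|\bar\partial\wt f|\le C_p\ell^{-1}(|\operatorname{Im}z|/\ell)^p$ for all $p$. Integrating the expansion with $\varrho=\min_s|\operatorname{Im}z_s|$ proves the lemma.
\end{proof}

The leading terms are known \cite{Jo,Sh1}. The limiting mean is $\int f\rho_1$. The limiting variance of $L(\xi\circ F)$ is $\iint\xi'(t)\xi'(t')\mathcal C(t,t')\rd t\rd t'$, where
\begin{equation}\label{eq:cov}
\mathcal C(t,t')=\frac1{\beta\pi^2}\log\bigg|\frac{\sin\frac12(\vartheta(t)+\vartheta(t'))}{\sin\frac12(\vartheta(t)-\vartheta(t'))}\bigg|.
\end{equation}
On the circle, $\rho_1=0$ and $\mathcal C=-(\beta\pi^2)^{-1}\log|\sin\pi(t-t')|$.

\subsection{Flat gases}

Fix an even smooth function $\theta$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Put $\phi_r(a)=\beta\theta(a/r)/a$. Let $n=\lfloor cN\rfloor$ with $c>0$ small.

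\begin{definition}
Consider an increasing random sequence $(x_j)$ of at most $N^C$ points in $[-N^C,N^C]$, whose labels include all $|j|\le10n$. Suppose its density is proportional to $\exp(\sum_{j<k}U(x_j,x_k)+\sum_jU_0(x_j))$, with $U$ symmetric. We call it {\rm flat} if:

{\rm(a)} outside a negligible event, $|x_j-j|\le M$ for all $|j|\le10n$;

{\rm(b)} $\wt U(a,b)=U(a,b)-\beta\log|a-b|$ is smooth on $[-4n,4n]^2$, and its derivatives of order $l\ge1$ are $O(N^{-l})$;

{\rm(c)} $f(a)=U_0'(a)+\sum_k[\partial_1U(a,x_k)-\phi_n(a-x_k)]$ satisfies $\sup_{|a|\le n}|f^{(l)}(a)|\prec N^{-1-l}$ for $l\ge0$.
\end{definition}

\begin{lemma}\label{lem:flat}
The following gases are flat, uniformly in their parameters.

{\rm(i)} $x_j=N\wt F(\lambda_{i+j})-Nt$ under \eqref{eq:mu}. Here $t\in F(J)$, $|i-Nt|\le1$, and $\wt F$ equals $F$ or $F_N$ near $J$ and is extended to a uniformly smooth diffeomorphism.

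{\rm(ii)} The circular ensemble with $N'\in[N,N^C]$ points, rescaled to $(-N'/2,N'/2]$, with the middle point labelled $0$; and its shifts $(x_{i+j}-i)_j$, $|i|\le n$.

{\rm(iii)} The image of {\rm(ii)} under $\Psi=\mathrm{id}+\psi$, where $\psi$ is supported in $[-2n,2n]$ and $\psi^{(l)}=O(N^{-l})$ for $l\ge0$.
\end{lemma}

\begin{proof}
Property (a) follows from \eqref{eq:rig}, and (b) is immediate. For (i), let $T$ be the map $x\mapsto\lambda$. Then $U=\beta\log|T(a)-T(b)|$ and $U_0=-N\beta V(T)/2+\log T'$. The $l$-th derivative in $a$ of the summand in $f$ has total variation $O(N^{-1-l})$ as a function of $\lambda_k$. By \eqref{eq:rig} we may replace the sum by an integral against $N\rho$. The principal value integral of $\partial_1U$ cancels the term $-N\beta V'(T)T'/2$, by the equilibrium relation. That of $\phi_n$ is $O(1/N)$, with the corresponding bounds on derivatives, because $\phi_n$ is odd and $\rho/\wt F'=1+O(1/N)$ smoothly.

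For (ii), the summand is $\frac{\beta\pi}{N'}\cot\frac{\pi(a-x_k)}{N'}-\phi_n(a-x_k)$. It obeys the same bounds and has mean zero over a period. For (iii), let $\Theta=\Psi^{-1}$. The new function $f$ is
\[
\Theta''/\Theta'+\Theta'\,f(\Theta)+\sum_k\big[\Theta'(a)\phi_n(\Theta(a)-x_k)-\phi_n(a-\Psi(x_k))\big].
\]
The last sum has $O(N)$ nonzero terms, each with $l$-th derivative $O(N^{-2-l})$.
\end{proof}

The {\it reference measure} $Q$ is the unshifted gas (ii), with $N^2\le N'\le N^C$.

\section{Local equilibrium measures}\label{sec:local}

\subsection{Definition and rigidity}

Let $N^{1/2}\le R\le n/8$ be an integer. A {\it boundary condition} is an increasing sequence $y=(y_k)_{k\in\Z,\,|k|\ge R}$ with $y_k-k$ bounded. It is {\it good} if $|y_k-k|\le3M$ for all $k$. Sums over $k$ are taken symmetrically at infinity.

The {\it block} consists of ordered points $(x_j)_{|j|<R}$ in $(y_{-R},y_R)$. Fix an integer $q$, let $a_0=y_{-R}+R$, and define
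\[
\mathfrak m=\sum_{|j|<R}(\delta_{x_j}-\delta_{j+a_0}),\qquad \tau_l=\int\Big(\frac{a-a_0}R\Big)^l\mathfrak m(\rd a),\quad1\le l\le q.
\]
The $\tau_l$ are invariant under a common translation of $x$ and $y$. They are $O_\prec(1)$ on rigid configurations. For $g\in[-1,1]^q$ let $\mu_{y,g}$ be the probability measure on the block whose logarithmic gradient is
\[
G_j^{y,g}(x)=\sum_{|k|<R,\,k\ne j}\frac\beta{x_j-x_k}+\sum_{|k|\ge R}\frac\beta{x_j-y_k}+H(x_j),\qquad H(a)=\sum_l\frac{lg_l(a-a_0)^{l-1}}{R^l}.
\]
Write $\mu_y=\mu_{y,0}$, so that $\mu_{y,g}$ is proportional to $e^{g\cdot\tau}\mu_y$. For $y_k=k$ and $g=0$ we write $\mu_0$ and $G^0$.

Given a configuration $x$ and an integer $R'\in[4R,n/2]$, let $y(x)$ agree with $x$ for $R\le|k|\le R'$ and continue with unit gaps beyond $\pm R'$.

\begin{lemma}\label{lem:cond}
For a flat gas, outside a negligible event, $y=y(x)$ is good and the law of the block given all other particles is proportional to $e^W\mu_y$, where
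\[
W=\int v\rd\mathfrak m+\frac12\iint\wt U\rd\mathfrak m\rd\mathfrak m,\qquad\sup_{|a|\le2R}|v^{(l)}(a)|\prec R'^{-l}\quad(l\ge1).
\]
The function $v$ depends only on the particles outside the block.
\end{lemma}

\begin{proof}
Expanding the pair interaction around the points $j+a_0$ gives this form of $W$, with
\begin{align*}
v'(a)=f(a)-\partial_1\wt U(a,a)&+\sum_{|k|<R}\big[\partial_1\wt U(a,k+a_0)-\partial_1\wt U(a,x_k)\big]\\
&+\sum_{|k|>R'}\phi_n(a-x_k)-\sum_{|k|>R'}\frac\beta{a-y_k}.
\end{align*}
The first line is $O_\prec(1/N)$. In the second, replacing $x_k$ and $y_k$ by $k$ costs $O_\prec(1/R')$. What remains is a Riemann sum of the odd function $\phi_n(a)-\beta/a$, and is $O(1/n)$. Each differentiation gains a factor $1/R'$ in these bounds.
\end{proof}

A density $p$ is {\it log-supermodular} if $p(x\vee x')p(x\wedge x')\ge p(x)p(x')$. By the FKG inequality \cite{KR}, increasing functions are then positively correlated. The measures $\mu_{y,g}$ and $Q$ have this property, since each pair factor, with the ordering constraint included, is a log-concave function of a difference. The property survives fixing some coordinates, restricting to a box, and applying an increasing map to each coordinate.

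\begin{lemma}\label{lem:fkg}
Let $p,p'$ be log-supermodular densities whose supports are the ordered points of two boxes. Suppose that all endpoints of the second box are at least those of the first, that the supports have a common interior point, and that $\partial_j\log p'\ge\partial_j\log p$ for all $j$ on their intersection $\Omega$. Then $p'$ stochastically dominates $p$.
\end{lemma}

\begin{proof}
The set $\Omega$ is increasing in the support of $p$ and decreasing in that of $p'$, and $p'/p$ is increasing on $\Omega$. Three applications of FKG give $p\le p(\cdot|\Omega)\le p'(\cdot|\Omega)\le p'$ in the stochastic order.
\end{proof}

\begin{lemma}\label{lem:locrig}
Under $\mu_{y,g}$ we have $\max_j|x_j-j|\prec1$, uniformly in good $y$ and in $g$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:cond} to $Q$. By Markov's inequality we can choose the outside particles so that the conditional law $p'\propto e^W\mu_{y'}$ is rigid and $y'$ is good. Here $\partial_1\partial_2\wt U=O(N^{-4})$, so $\partial_jW\prec1/R$ at every configuration of the block. Translate $p'$ to the right by $b=M^{C}$. For $a$ in both intervals, the force of the translated boundary exceeds that of $y$ by
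\[
\sum_{|k|\ge R}\frac{\beta(y_k'+b-y_k)}{(a-y_k'-b)(a-y_k)}\ge\frac{cb}R.
\]
For large $C$ this exceeds $|H|+|\partial_jW|$. By Lemma \ref{lem:fkg} the translate dominates $\mu_{y,g}$. The lower bound is symmetric.
\end{proof}

\subsection{Changing the boundary condition}

\begin{proposition}\label{prop:hom}
For good $y$ and any $g$ there is a deterministic smooth function $\psi_{y,g}$, with $\psi_{y,g}^{(l)}\prec R^{-l}$ on $[-R/2,R/2]$ for $l\ge0$, such that the following holds. If $x\sim\mu_{y,g}$ and $z\sim\mu_0$, then the laws of $(x_j)_{|j|\le R/5}$ and $(z_j+\psi_{y,g}(z_j))_{|j|\le R/5}$ are at total variation distance $O_\prec(R^{-1/500})$.
\end{proposition}

\begin{proof}
{\it The deformation.} Let
\[
\cK\zeta(a)=\beta\,\mathrm{p.v.}\!\int\frac{\zeta(a)-\zeta(b)}{(a-b)^2}\rd b=\beta\pi(-\Delta)^{1/2}\zeta(a).
\]
Let $\zeta$ be the bounded solution of $\cK\zeta=H$ on $(-R,R)$ that equals $y_k-k$ on $[k,k+1)$ for $k\ge R$, and on $(k-1,k]$ for $k\le-R$. It is a particular solution, smooth on the scale $R$, plus the integral of bounded exterior data against M.~Riesz's Poisson kernel $\frac1{\pi|a-b|}\big(\frac{R^2-a^2}{b^2-R^2}\big)^{1/2}$ \cite{La}. Hence $\zeta\prec1$ on $\R$, and $\zeta^{(l)}\prec R^{-l}$ on $[-2R/3,2R/3]$.

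Our barrier is
\[
\mathfrak b(a)=\big[(1-a^2/R^2)^{-1/2}+(1-a^2/R^2)^{1/2}\big]\mathbf 1_{|a|<R}.
\]
The Hilbert transforms of the arcsine and semicircle laws give $\cK\mathfrak b=\beta\pi/R$ on $(-R,R)$. Set
\[
\ell=R^{0.8},\qquad w=R^{0.98},\qquad\epsilon=M^{C_0}R^{-0.01}.
\]
Let $\chi$ be a smooth even probability density on the scale $\ell$, supported in $[-\ell,\ell]$. For $s\in\{0,\pm\epsilon\}$ put $\psi_s=(\zeta+s\mathfrak b)*\chi$ and $\Psi_s=\mathrm{id}+\psi_s$. Then $\psi_s^{(l)}\prec R^{0.1}\ell^{-l}$ on $\R$, so $\Psi_s$ is increasing. We will take $\psi_{y,g}=\psi_0$.

We claim that for rigid $z$ and $|z_j|\le R-w$,
\begin{equation}\label{eq:force}
\Psi_s'(z_j)G_j^{y,g}(\Psi_sz)+\frac{\Psi_s''(z_j)}{\Psi_s'(z_j)}-G_j^0(z)=-\frac{s\beta\pi}R+O_\prec(R^{-1.06}).
\end{equation}
Drop the index $s$, and put $a=z_j$ and $z_k=k$ for $|k|\ge R$. First replace $y_k$ by $\Psi(k)$. This changes the left side by
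\[
O\bigg(\bigg|\int_{|b|>R}\frac{\zeta(b)-\psi(b)}{(a-b)^2}\rd b\bigg|\bigg)+O_\prec(R^{-1.4}).
\]
Move the convolution onto $\mathbf 1_{|b|>R}(a-b)^{-2}$. The integral of $|\zeta|+\mathfrak b$ within distance $\ell$ of $\pm R$ is $O_\prec(R^{0.9})$. So the change is $O_\prec(R^{0.9}w^{-2})=O_\prec(R^{-1.06})$.

After this replacement, the term of index $k$ is $\kappa(z_k)/(1+\Delta(z_k))$, where
\[
\Delta(b)=\frac{\psi(a)-\psi(b)}{a-b},\qquad\kappa(b)=\beta\,\frac{\psi'(a)-\Delta(b)}{a-b}.
\]
We have $\Delta\prec R^{0.1}/(\ell+|a-b|)$, $\kappa\prec R^{-0.7}/(\ell+|a-b|)$ and $\int|\kappa'|\prec R^{-1.5}$. By \eqref{eq:riemann}, the sum over $k$ is $\int\kappa+O_\prec(R^{-1.4})$. Moreover
\[
\int\kappa=-\cK\psi(a)=-H*\chi(a)-s\beta\pi/R.
\]
Since $\Psi'H(\Psi)-H*\chi\prec R^{-1.2}$ and $\Psi''\prec R^{-1.5}$, this proves \eqref{eq:force}.

\smallskip\noindent
{\it A coupling.} Let $x'=\Psi_\epsilon z$. Call the indices $R-2w<|j|<R$ the layer. There $\epsilon\,\mathfrak b*\chi(z_j)\ge cM^{C_0}$. By Lemma \ref{lem:locrig}, if $C_0$ is large, we can restrict $x$ and $x'$ to boxes, at negligible cost, with three properties: $z$ is rigid; $x_j\le x_j'$ for all allowed values in the layer; and the other coordinates range over the same intervals $[j-M^{C_1},j+M^{C_1}]$ in both systems, with $C_1$ large.

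Fix any values of the two layers and compare the laws of the other coordinates. By \eqref{eq:force}, the logarithmic gradient of the law of $x'$ is at least $G^{y,g}_j(x')$, because $\epsilon/R\ge R^{-1.01}$. Also $G_j^{y,g}$ is increasing in the coordinates of the layer. Lemma \ref{lem:fkg} shows that $\Psi_\epsilon z$ dominates $x$, up to negligible events. In the same way $x$ dominates $\Psi_{-\epsilon}z$.

Couple the systems so that $x\le\Psi_\epsilon z$ outside a negligible event. The second domination gives $\E[\Psi_\epsilon(z_j)-x_j]\le2\epsilon\,\E\,\mathfrak b*\chi(z_j)$, up to a negligible error. Since $\int\mathfrak b\le CR$, the differences $e_k=x_k-\Psi_0(z_k)$ satisfy
\begin{equation}\label{eq:L1}
\frac1R\sum_{|k|<R}\E|e_k|\prec R^{-0.01}.
\end{equation}

\noindent
{\it Total variation.} Let $h=R^{-1/500}$. Choose $\Lambda$ uniformly in $[R/4,R/3]$, independently of the rest, and put $d_k=\big||z_k|-\Lambda\big|$. By rigidity, \eqref{eq:L1} and Markov's inequality, outside an event of probability $O_\prec(h)$ we have
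\[
\min_kd_k\ge h,\qquad\sum_k\frac{|e_k|}{1+d_k}\le h^4,\qquad\text{and hence}\qquad\sum_k\frac{|e_k|}{d_k}\le2h^3.
\]
Then $z$ and $\Psi_0^{-1}x$ have the same labels in $(-\Lambda,\Lambda)$. Let $\pi$ and $\wt\pi$ be the laws of these particles in the two systems, each conditioned on $\Lambda$ and on its own remaining particles. It suffices to bound $\|\pi-\wt\pi\|$.

Let $(v_j)$ be a configuration in $(-\Lambda,\Lambda)$ and $t_j=\Lambda-|v_j|$. The Hessian of $-\log\pi$ is at least the diagonal matrix with entries $\beta\sum_{|z_k|>\Lambda}(v_j-z_k)^{-2}\ge M^{-C}(1+t_j)^{-1}$. Apply the Brascamp--Lieb inequality \cite{BL} to the square root of $\rd\wt\pi/\rd\pi$. This bounds the Hellinger distance, and gives
\[
\|\pi-\wt\pi\|^2\prec\int\sum_j(1+t_j)\Big(\partial_j\log\frac{\rd\wt\pi}{\rd\pi}\Big)^2\rd\wt\pi.
\]
The singular terms cancel in the ratio, so the integrand is polynomially bounded and we may assume that $v$ is rigid. Use \eqref{eq:force} with $s=0$, for $v$ completed by the remaining particles of $z$. We obtain
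\[
\partial_j\log\frac{\rd\wt\pi}{\rd\pi}\prec R^{-1.06}+\sum_{|z_k|>\Lambda}\frac{|e_k|}{(t_j+d_k)^2}\prec R^{-1.06}+\frac{h^2}{1+t_j}.
\]
Therefore $\|\pi-\wt\pi\|^2\prec R^{-0.12}+h^4$, which completes the proof.
\end{proof}

\subsection{Dependence on the deformation}

\begin{lemma}\label{lem:smooth}
Let $N^{c}\le r\le n$ for some fixed $c>0$. Let $p$ be the density of $Q$, of its Palm measure at $0$, or of $\mu_y$ with $y$ good; in the last case assume $r\le R/10$. Let $\xi_1,\dots,\xi_s$ be supported in $[-4r,4r]$, with $\xi_i^{(l)}\prec r^{-l}$ for $l\ge0$, and with $\xi_i(0)=0$ in the Palm case. Let $p_u$ be the density of the image of $p$ under $a\mapsto a+\sum u_i\xi_i(a)$. Then for $|u|\prec1$ and every $\alpha$,
\[
\|\partial_u^\alpha p_u/p_u\|_{L^2(p_u)}\prec1.
\]
\end{lemma}

\begin{proof}
The measure $p_u$ is rigid. (Passing to the Palm measure multiplies the exceptional probability by at most $N'$.) So it suffices to show that the $u$-derivatives of $\log p_u$ are $O_\prec(1)$ on rigid configurations and polynomially bounded on all configurations.

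The Jacobian contributes $O(r)$ terms of size $O_\prec(1/r)$. The other terms are derivatives of $\log p$, of some order $k\ge1$, along vectors $(\chi_i(x_j))_j$, where the $\chi_i$ obey the same bounds as the $\xi_i$. For $k\ge2$ they are at most
\[
C\sum_{j\ne j'}\prod_{i=1}^k\frac{|\chi_i(x_j)-\chi_i(x_{j'})|}{|x_j-x_{j'}|}\prec1,
\]
where fixed particles are included in the sum. For $k=1$, \eqref{eq:riemann} gives $\partial_j\log p=\sum_{j'\ne j}\phi_r(x_j-x_{j'})+O_\prec(1/r)$. So, up to $O_\prec(1)$, the term equals
\[
\frac12\sum_{j,j'}(\chi_1(x_j)-\chi_1(x_{j'}))\phi_r(x_j-x_{j'}).
\]
This kernel has integral zero, and its gradient is $O_\prec(r^{-2})$ on a square of side $O(r)$. Hence the sum is $O_\prec(1)$. All singularities have cancelled in these expressions, which also gives the polynomial bound.
\end{proof}

\section{Comparison with the circular ensemble}\label{sec:comp}

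\subsection{The comparison theorem}

Fix an integer $m\ge0$. Let $\cO(r)$ be the space of observables
\[
\Phi(x)=\sum_{k=0}^mx_0^k\,\Phi_k\big((x_j-x_0)_{|j|\le r}\big),\qquad\|\Phi\|=\max_k\|\Phi_k\|_\infty<\infty,
\]
with $\Phi_k$ measurable. From now on $\Psi_u(a)=a+\sum_{l=0}^du_la^l$ may have a constant term, and
\[
\cA=\{\alpha=(\alpha_0,\dots,\alpha_d):\ \alpha_0\le m,\ |\alpha|\le d\}.
\]
Note that $\alpha_0$ does not contribute to $|\alpha|$. Define
\[
\cD_\alpha\Phi=\partial_u^\alpha\,\E_Q\Phi(\Psi_ux)\big|_{u=0},
\]
where $\Psi_u-\mathrm{id}$ is multiplied by the cutoff $\theta(a/n)$. For $\Phi\in\cO(r)$ with $N^c\le r\le n/2$ we may use the cutoff $\theta(a/2r)$ instead. By rigidity this changes the expectation negligibly, and by Lemma \ref{lem:smooth} and interpolation the same is true of its derivatives. We leave the cutoffs implicit. In particular,
\begin{equation}\label{eq:Dbound}
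\cD_\alpha\Phi\prec r^{|\alpha|}\|\Phi\|,\qquad\Phi\in\cO(r).
\end{equation}

\begin{theorem}\label{thm:comp}
Fix $\eta\in(0,1/2)$ and an integer $D\ge1$. Put $\kappa=\eta/(10^4D)$ and $d=\lceil1/\kappa\rceil$, and fix any $m$. For every flat gas $P$ and $N^{1/2}\le r\le N^{1-\eta}$ there are numbers $c_\alpha\prec r^{-|\alpha|}$ such that
\begin{equation}\label{eq:comp}
\E_P\Phi=\sum_{\alpha\in\cA}c_\alpha\cD_\alpha\Phi+O_\prec(N^{-D}\|\Phi\|)\qquad\text{for all }\Phi\in\cO(r).
\end{equation}
\end{theorem}

\subsection{Enlarging the window}

In this subsection and in Lemma \ref{lem:contr}, $N^{1/2}\le r\le N^{1-\eta/2}$ and
\[
R=\lceil rN^\kappa\rceil,\qquad R'=\lceil RN^\kappa\rceil,\qquad D_1=2(D+d),\qquad q=\lceil(D_1+2)/\kappa\rceil.
\]
Let $\mathcal P$ be the space of polynomials of degree at most $2q$ in $\tau=(\tau_1,\dots,\tau_q)$. Write $|p|$ for the largest absolute value of a coefficient of a polynomial $p$.

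In Lemma \ref{lem:cond}, expand $v$ and $\wt U$ to order $q$ around $a_0$. On rigid configurations, $W$ becomes a quadratic polynomial in $\tau$ with coefficients $O_\prec(N^{-\kappa})$, up to an error $O_\prec(N^{-D_1})$. Then expand the exponential to order $q$. Both $\mu_y$ and the conditional law are rigid. So for any flat $P$, outside a negligible event,
\begin{equation}\label{eq:poly}
P(\,\cdot\mid x_k,\,|k|\ge R)=p_P(\tau)\,\mu_{y(x)}+O_\prec(N^{-D_1}),\qquad p_P\in\mathcal P,\quad|p_P|\prec1,
\end{equation}
in total variation. The polynomial $p_P$ depends on $P$ and on the outside particles, but the space $\mathcal P$ does not.

\begin{lemma}\label{lem:poly}
Let $y$ be good and $p\in\mathcal P$.

{\rm(i)} We have $|p|\prec\|p(\tau)\|_{L^2(\mu_y)}$.

{\rm(ii)} For any fixed $D_2$, the signed measure $p(\tau)\mu_y$ is within $O(N^{-D_2}|p|)$ of a finite sum $\sum_ib_i\mu_{y,g_i}$ with $\sum|b_i|\prec|p|$.
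\end{lemma}

\begin{proof}
(i) Choose $\xi_k\in C_c^\infty((-\frac14,\frac14))$ with $l\int\xi_k(s)s^{l-1}\rd s=\delta_{kl}$ for $1\le k,l\le q$. The deformation $a\mapsto a+\sum u_k\xi_k(a/R)$ changes $\tau$ into $\tau+u+O_\prec(1/R)$, and the same bound holds for the $u$-derivatives of the error. Differentiate the expectation of $p$ at $u=0$. By Lemma \ref{lem:smooth},
\[
\E_{\mu_y}(\partial^\gamma p)(\tau)\prec\|p(\tau)\|_{L^2(\mu_y)}+|p|/R
\]
for all $\gamma$. The map $p\mapsto(\E_{\mu_y}\partial^\gamma p)_\gamma$ is triangular, with diagonal entries $\gamma!$ and all entries $O_\prec(1)$. Invert it and absorb the term $|p|/R$.

(ii) All the $\mu_{y,g}$ are carried, up to negligible mass, by one set on which $|\tau|\le M^{C_1}$. Write $\tau^\gamma=\partial_g^\gamma e^{g\cdot\tau}|_{g=0}$. Replace the derivative by a finite difference formula of high order $k$ with mesh $h=M^{-C_1-1}$. Its weights are $O_k(h^{-2q})$, and its error on that set is $O_k(h^{-2q}M^{-k})$. This is $O(N^{-D_2})$ for large $k$. On the same set, $e^{g\cdot\tau}\mu_y$ is a bounded multiple of $\mu_{y,g}$ at each node $g$.
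\end{proof}

For $\Phi\in\cO(r)$ let $p_{\Phi,y}(\tau)$ be the orthogonal projection of $\Phi$ onto $\mathcal P$ in $L^2(\mu_y)$, and set
\[
\cT\Phi(x)=p_{\Phi,y(x)}(\tau)\;\mathbf 1\big(|x_j-x_0-j|\le2M\text{ for all }|j|\le R'\big).
\]
Like $\Phi$, this is a polynomial of degree at most $m$ under translations of $x$. Its norm is therefore controlled by its values for $|x_0|\le1$, and there $y(x)$ is good whenever the indicator is nonzero. Since $\|p_{\Phi,y}\|_{L^2(\mu_y)}^2=\E_{\mu_y}\Phi\,p_{\Phi,y}$, Lemma \ref{lem:poly} shows that $\cT\Phi\in\cO(R')$ and
\begin{equation}\label{eq:Tnorm}
\|\cT\Phi\|\prec\sup_{y\text{ good},\,g}|\E_{\mu_{y,g}}\Phi|+N^{-D_1}\|\Phi\|\prec\|\Phi\|.
\end{equation}

By \eqref{eq:poly} and orthogonality, every flat gas satisfies
\begin{equation}\label{eq:Tinv}
\E_P(\cT\Phi-\Phi)\prec N^{-D_1}\|\Phi\|.
\end{equation}
By Lemma \ref{lem:flat}(iii), this applies to the image of $Q$ under $\Psi_u$ for $|u_l|\le N^{-l}$. Lemma \ref{lem:smooth} and interpolation in the variables $N^lu_l$ then give
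\begin{equation}\label{eq:TD}
\cD_\alpha(\cT\Phi-\Phi)\prec N^{d-D_1/2}\|\Phi\|=N^{-D}\|\Phi\|,\qquad\alpha\in\cA.
\end{equation}

\subsection{The iteration}

\begin{lemma}\label{lem:contr}
For $\Phi\in\cO(r)$,
\[
\|\cT\Phi\|\prec\max_{\alpha\in\cA}R^{-|\alpha|}|\cD_\alpha\Phi|+N^{-1/1000}\|\Phi\|.
\]
\end{lemma}

\begin{proof}
Assume $\|\Phi\|=1$ and let $e=N^{-1/1000}$. Suppose that $\psi^{(l)}\prec R^{-l}$ on $[-R/2,R/2]$, and put $u(\psi)=(R^l\psi^{(l)}(0)/l!)_{0\le l\le d}$. On the scale $r$, the $l$-th Taylor term of $\psi$ is a smooth function of size $O_\prec(N^{-\kappa l})$. The Taylor remainder has size $O_\prec(N^{-\kappa(d+1)})$, which is $O_\prec(e)$. The dependence of $\Phi$ on the constant term is polynomial of degree at most $m$. So Lemma \ref{lem:smooth} and Taylor's formula give a polynomial $p$ in the span of $\{u^\alpha\}_{\alpha\in\cA}$, independent of $\psi$ and with $|p|\prec1$, such that
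\[
\E_{\mu_0}\Phi(z+\psi(z))=p(u(\psi))+O_\prec(e).
\]
For $v\in[-1,1]^{d+1}$ let $S_v(a)=a+\sum_lv_l(a/R)^l$. The same argument for $Q$ gives
\begin{equation}\label{eq:Qtaylor}
\E_Q\Phi(S_vx)=\sum_{\alpha\in\cA}R^{-|\alpha|}\cD_\alpha\Phi\,\frac{v^\alpha}{\alpha!}+O_\prec(e).
\end{equation}
The Taylor data of $S_v\circ(\mathrm{id}+\psi)-\mathrm{id}$ are $u(\psi)+v+O_\prec(1/R)$. Since $R^{-1/500}\le e$, Proposition \ref{prop:hom} yields
\begin{equation}\label{eq:ytaylor}
\E_{\mu_{y,g}}\Phi(S_vx)=p\big(u(\psi_{y,g})+v\big)+O_\prec(e).
\end{equation}

By \eqref{eq:poly} and Lemma \ref{lem:poly}(ii), the law of the block under $Q$ is, up to $O_\prec(N^{-D_1})$, a signed mixture of the measures $\mu_{y,g}$. Integrating \eqref{eq:ytaylor}, we get
\[
\E_Q\Phi(S_vx)=\int p(u+v)\,\nu(\rd u)+O_\prec(e).
\]
Here $\nu$ is a signed measure, independent of $v$, with mass $1$ and total variation $O_\prec(1)$, supported in $|u|\prec1$. The map $p\mapsto\int p(u+\cdot)\,\nu(\rd u)$ preserves the span of $\{u^\alpha\}_{\alpha\in\cA}$. It is triangular with unit diagonal and entries $O_\prec(1)$, so its inverse is $O_\prec(1)$. Comparing with \eqref{eq:Qtaylor}, we find
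\[
|p|\prec\max_\alpha R^{-|\alpha|}|\cD_\alpha\Phi|+e.
\]
Insert this in \eqref{eq:ytaylor} with $v=0$, and use \eqref{eq:Tnorm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Let $\Phi^{(0)}=\Phi$ and $\Phi^{(k+1)}=\cT\Phi^{(k)}$ for $k<1000D$, where $\cT$ is built each time for the current window. Each step multiplies the window by at most $2N^{2\kappa}$, so all windows stay below $N^{1-\eta/2}$. By \eqref{eq:TD} and Lemma \ref{lem:contr},
\[
\|\Phi^{(k+1)}\|\prec\max_\alpha r^{-|\alpha|}|\cD_\alpha\Phi|+N^{-D}\|\Phi\|+N^{-1/1000}\|\Phi^{(k)}\|.
\]
Iterating and using \eqref{eq:Tinv}, we obtain
\[
|\E_P\Phi|\le M^C\Big(\max_\alpha r^{-|\alpha|}|\cD_\alpha\Phi|+N^{-D}\|\Phi\|\Big).
\]
Thus $\E_P$ defines a functional of norm at most $M^C$ on the subspace of $\R^{\cA}\oplus\cO(r)$ formed by the vectors $((r^{-|\alpha|}\cD_\alpha\Phi)_\alpha,\,N^{-D}\Phi)$. A Hahn--Banach extension gives \eqref{eq:comp}.
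\end{proof}

We will also use \eqref{eq:comp} for polynomials in sums of the form
\begin{equation}\label{eq:additive}
\sum_j\xi(x_j/L)\,\Phi(x_{j+1}-x_j,\dots,x_{j+K}-x_j),
\end{equation}
with $\xi\in C_c^\infty((-\frac12,\frac12))$, $\Phi$ bounded, $N^c\le L\le r$ and $K\le r/4$. To do so, write $x_j=(x_j-x_0)+x_0$, expand to order $m$ in $x_0$, and multiply by the indicator that $|x_j-x_0-j|\le2M$ for all $|j|\le r$. The number $d$ does not depend on $m$. So for large $m$ we get an element of $\cO(r)$ that is within $O_\prec(N^{-D-d})$ of the observable when $|x_j-j|\le M$ for $|j|\le r$. In our applications its norm is $O_\prec(1)$. By Lemma \ref{lem:smooth}, \eqref{eq:comp} then holds for the original observable with error $O_\prec(N^{-D})$.

\section{Identification of the coefficients}\label{sec:coef}

In this section the integer $d$ of Theorem \ref{thm:comp} is called $d_1$, to distinguish it from the order $d$ in Theorem \ref{thm:main}.

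\subsection{The limiting measures}

\begin{lemma}\label{lem:limit}
{\rm(i)} Let $K\le N^{1/2}$. Both $\Pi^{(N)}$ and the law of $(x_j-x_0)_{1\le j\le K}$ in the circular ensemble with $N$ points are within $CN^{-1/3}$ of $\Pi$.

{\rm(ii)} Each $\Pi_\alpha$ is a signed measure, and $\|\Pi_\alpha\|\le C_{\alpha,\e}K^{|\alpha|+\e}$.

{\rm(iii)} Fix $\alpha$ and $D$. Let $K\le r$ and $N^c\le r\le n/2$. If $N'$ is at least a sufficiently large power of $N$, then $\partial_u^\alpha\Pi^{(N')}(\Phi\circ\Psi_u)|_{u=0}=\Pi_\alpha(\Phi)+O(N^{-D}\|\Phi\|_\infty)$, where $u_0=0$ and the cutoff is $\theta(a/2r)$.
\end{lemma}

\begin{proof}
(i) Let $C_N$ be the second of the two laws. Apply Theorem \ref{thm:comp} with $m=0$, $D=1$ and $r=N^{0.9}$ to the circular ensemble and its shifts. The choice $\Phi=1$ gives $c_0=1+O_\prec(1/N)$. By \eqref{eq:Dbound}, the other terms are $O_\prec(N^{-0.4})$. So the gap law at each label $|i|\le n$ is within $O_\prec(N^{-0.4})$ of $C_{N'}$, for all $N'\in[N^2,N^4]$. The same holds for $\Pi^{(N)}$, which by rotation invariance and rigidity is the average of these laws up to $O_\prec(1/N)$.

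Chaining along $N,N^2,N^4,\dots$ shows that both sequences converge to a common limit, at the stated rate. The circular ensemble converges to $\mathrm{Sine}_\beta$ \cite{KS,Na}. All intensities equal one, so the numbers of points in bounded intervals are uniformly integrable, and the Palm measures converge weakly. Hence the limit is $\Pi$. Together with rigidity, the rate also shows that $\Pi$ has moments of all orders.

(ii), (iii) Let $A_r(u)$ be the image of $\Pi^{(N')}$ under $\Psi_u$ with cutoff $\theta(a/2r)$, where $r\ge K$ and $N'$ is a large power of $r$. For $|u_l|\le r^{-l}$, Lemma \ref{lem:smooth} gives $\|\partial^\alpha A_r\|\le Cr^{|\alpha|+\e}$. By (i) and rigidity, $A_r(u)$ is within any prescribed power of $1/r$ of the image of $\Pi$ under $\Psi_u$. By interpolation, $\partial^\alpha A_r(0)-\partial^\alpha A_{2r}(0)$ is also smaller than any prescribed power of $1/r$. So $\partial^\alpha A_r(0)$ converges in total variation at such a rate. For smooth $\Phi$, interpolation identifies the limit as $\Pi_\alpha(\Phi)$. Starting from $r=K+C$ gives the bound in (ii).
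\end{proof}

We now introduce the observables that determine the $c_\alpha$. Choose $\xi_l\in C_c^\infty((-\frac12,\frac12))$ with $\int\xi_l'(s)s^k\rd s=\delta_{lk}$ for $1\le l\le d_1$ and $0\le k\le d_1$, and put
\[
Y_l=\sum_j\xi_l(x_j/r)-r\int\xi_l\prec1.
\]
In the variables $r^ku_k$, a derivative of $Y_l(\Psi_ux)$ of order $p\ge1$ at $u=0$ has the form
\begin{equation}\label{eq:Yder}
r^{-p}\sum_j\chi(x_j/r),\qquad\chi(s)=s^k\xi_l^{(p)}(s)\quad\text{for some }k.
\end{equation}
For $p=1$ this is $\delta_{lk}+O_\prec(1/r)$, and for $p\ge2$ it is $O_\prec(1/r)$. Hence, for any fixed polynomial $G$,
\begin{equation}\label{eq:DY}
r^{-|\alpha|}\cD_\alpha\,G(Y)=\E_Q(\partial^\alpha G)(Y)+O_\prec(1/r),
\end{equation}
with the convention that $\partial^\alpha G=0$ if $\alpha_0>0$.

\subsection{Proof of Theorem \ref{thm:main}}

Choose $\eta$ much smaller than $\delta$, $\e/(d+1)$ and $1/(d+1)$, and let $D=d+3$. For $N\in[N_0,4N_0]$ take
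\[
r=\ell_0N,\qquad\ell_0=N_0^{-\eta}/4,\qquad N'=N_0^{C}N,
\]
with $C$ a large integer. For $E\in J$ let $P$ be the gas of Lemma \ref{lem:flat}(i) with $\wt F=F$ near $J$ and $t=F(E)$. All the estimates below are uniform in $E$.

\smallskip\noindent
{\it Removing $u_0$.} Polynomials in the sums \eqref{eq:additive} do not depend on the labels. For them, rotation invariance of $Q$ lets us replace $\Psi_u$ by $\Psi_{\wt u}=\Psi_u(\cdot+s)$, where $s$ is the zero of $\Psi_u$ near the origin. Then $\wt u_0=0$, and every monomial $u^\alpha$ in the Taylor series of $\wt u^\gamma$ has $|\alpha|\ge|\gamma|$. By the chain rule, for these observables \eqref{eq:comp} becomes
\begin{equation}\label{eq:comp0}
\E_P\Phi=\sum_{\gamma\in\cA_0}\wt c_\gamma\cD_\gamma\Phi+O_\prec(N^{-D}),\qquad\wt c_\gamma\prec r^{-|\gamma|},
\end{equation}
where $\cA_0=\{\gamma\in\cA:\gamma_0=0\}$.

\smallskip\noindent
{\it Expansion of $\wt c_\gamma$.} Apply \eqref{eq:comp0} to the monomials $Y^{\gamma'}$, $\gamma'\in\cA_0$. This is a square linear system for the numbers $r^{|\gamma|}\wt c_\gamma$, with matrix $r^{-|\gamma|}\cD_\gamma Y^{\gamma'}$.

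In the original coordinates of $P$ and $Q$, the test functions in $Y_l$ and in \eqref{eq:Yder} do not depend on $N\in[N_0,4N_0]$, because $r/N$ and $r/N'$ do not. So by Lemma \ref{lem:mom}, the matrix and the moments $\E_PY^{\gamma'}$ are polynomials in $1/r$ of bounded degree, up to $O(N^{-D})$. Their coefficients are bounded, are continuous in $E$, and depend on $N_0$ but not on $N$. As in \eqref{eq:DY}, the constant term of the matrix is triangular with diagonal entries $\gamma!$. A Neumann series now gives
\[
\wt c_\gamma=p_{N_0}(1/N)+O(N_0^{-D+1/2}),\qquad N\in[N_0,4N_0],
\]
for a polynomial $p_{N_0}$ of bounded degree.

The numbers $\wt c_\gamma$ obtained from $N_0$ and from $2N_0$ agree up to $O(N^{-D+1/2})$. Indeed, both solve the system for the smaller value of $r$. The change of $N'$ is immaterial here by Lemma \ref{lem:limit}(i) and Lemma \ref{lem:smooth} with interpolation, since the Palm measure determines the local law of a stationary process. Comparing the two polynomials on $[2N_0,4N_0]$, we see that their $k$-th coefficients differ by $O(N_0^{k-D+1/2})$. Along dyadic $N_0$ these coefficients therefore converge for $k<D$, and are $O(N_0^{k-D+1/2})$ for $k\ge D$. Hence
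\begin{equation}\label{eq:cexp}
\wt c_\gamma=\sum_{k<D}b_{k,\gamma}(E)N^{-k}+O(N^{-D+1/2}),
\end{equation}
with $b_{k,\gamma}$ continuous. Since $\wt c_\gamma\prec N^{-(1-\eta)|\gamma|}$, we have $b_{k,\gamma}=0$ when $k\le d$ and $|\gamma|>k$. The observable $1$ gives $b_{0,0}=1$.

\smallskip\noindent
{\it The gap distribution at $E$.} Let $L=N^{\delta/2}$; we may assume $\delta<1$. Let $\omega_0\in C_c^\infty((-\frac12,\frac12))$ have integral $1$ and sufficiently many vanishing moments. Put
\[
\wt\Phi(x)=\frac1L\sum_j\omega_0(x_j/L)\,\Phi(x_{j+1}-x_j,\dots,x_{j+K}-x_j).
\]
Use the definition of the Palm measure and substitute $b=\Psi_u(a)$. This gives
\[
\E_Q\wt\Phi(\Psi_ux)=\frac1L\int\omega_0(b/L)\,\frac{\Pi^{(N')}\big(\Phi(\Psi_u(a+X)-b)\big)}{\Psi_u'(a)}\rd b,\qquad a=\Psi_u^{-1}(b).
\]
The map $X\mapsto\Psi_u(a+X)-b$ is again a polynomial without constant term. So the $\gamma$-th derivative of the quotient at $u=0$ is, up to a negligible error, a polynomial in $b$ of degree at most $d_1$. The integral against $\omega_0$ picks out its value at $b=0$. By Lemma \ref{lem:limit}(iii) and \eqref{eq:comp0},
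\begin{equation}\label{eq:palm}
\E_P\wt\Phi=\sum_{\gamma\in\cA_0}\wt c_\gamma\,\partial_u^\gamma\,\frac{\Pi(\Phi\circ\Psi_u)}{1+u_1}\bigg|_{u=0}+O_\prec(N^{-D}),
\end{equation}
where the derivative is expressed through the $\Pi_\alpha(\Phi)$, $|\alpha|\le|\gamma|$, by the Leibniz rule.

By Lemma \ref{lem:limit}(ii), the terms with $|\gamma|>d$ are $O_\prec((K/r)^{d+1})$. Inserting \eqref{eq:cexp} in the others gives
\begin{equation}\label{eq:atE}
\E_P\wt\Phi=\sum_{k\le d}N^{-k}\sum_{|\alpha|\le k}a_{k,\alpha}(E)\,\Pi_\alpha(\Phi)+O\big(N^\e(K/N)^{d+1}\big).
\end{equation}
Since $L/(N\ell)\le N^{-\delta/2}$ and $\omega_0$ has many vanishing moments,
\[
\omega(\lambda)=\int\omega(E)\,\frac NL\,\omega_0\Big(\frac{NF(\lambda)-NF(E)}L\Big)\rho(E)\rd E+O(N^{-D-1}).
\]
So integrating \eqref{eq:atE} against $\omega\rho$ proves the estimate of the theorem. Finally, an asymptotic expansion at fixed $K$ is unique. Hence the measures $\sum_\alpha a_{k,\alpha}(E)\Pi_\alpha$ do not depend on $d$, $\delta$, $\e$ or $J$, and one family of functions $a_{k,\alpha}$ serves for all of them. \qed

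\subsection{Proof of Theorem \ref{thm:single} and Corollary \ref{cor:circ}}

Let $P$ be the gas of Lemma \ref{lem:flat}(i) with $\wt F=F_N$ near $J$ and $t=i/N$. Apply Theorem \ref{thm:comp} with $D=4$, $r=N^{1-\eta}$ and $\eta$ small, and with $N'$ a large power of $N$. Let $c_1$, $c_{11}$ and $c_2$ be the coefficients of $\partial_{u_1}$, $\partial_{u_1}^2$ and $\partial_{u_2}$. The observable $1$ gives $c_0=1+O_\prec(N^{-4})$.

The unfolding $F_N$ contains the correction $\rho_1$. So Lemma \ref{lem:mom} shows that $\E_PY_l$ and $\E_QY_l$ are $O_\prec(1/r)$. Using \eqref{eq:DY} for $G=Y_1$, $Y_2$ and $Y_1^2$, we obtain
\[
rc_1\prec\frac1r,\qquad r^2c_2\prec\frac1r,\qquad2r^2c_{11}=\E_PY_1^2-\E_QY_1^2+O_\prec(1/r).
\]
Let $\Gamma(t,t')=\mathcal C(t,t')+(\beta\pi^2)^{-1}\log|t-t'|$, which is smooth, and let $\ell_0=r/N$. By Lemma \ref{lem:mom} and \eqref{eq:cov}, the logarithmic parts of the two variances cancel. Up to $O_\prec(1/r)$,
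\[
\E_PY_1^2-\E_QY_1^2=\iint\xi_1'(s)\xi_1'(s')\,\Gamma(t+\ell_0s,t+\ell_0s')\rd s\rd s'=\ell_0^2\,\partial_1\partial_2\Gamma(t,t).
\]
The last step uses the moment conditions on $\xi_1'$ and $\ell_0^{d_1}\le1/N$. A Taylor expansion of \eqref{eq:cov} gives
\[
\partial_1\partial_2\Gamma(t,t)=-\frac1{\beta\pi^2}\bigg[\frac{\vartheta'^2}{4\sin^2\vartheta}+\frac{\vartheta'^2}{12}+\frac16\Big(\frac{\vartheta'''}{\vartheta'}-\frac{3\vartheta''^2}{2\vartheta'^2}\Big)\bigg]=-\frac{\sigma(t)}{3\beta}.
\]
Therefore
\begin{equation}\label{eq:c2}
c_1\prec r^{-2},\qquad c_2\prec r^{-3},\qquad c_{11}=-\frac{\sigma(t)}{6\beta N^2}+O_\prec(r^{-3}).
\end{equation}

Let $\Phi$ be a function of $(x_j-x_0)_{1\le j\le K}$ with $|\Phi|\le1$, and put $K_1=K+N^\eta$. Then $\cD_\alpha\Phi$ is negligible for $\alpha_0>0$. By Lemma \ref{lem:limit} and interpolation, $\E_Q\Phi$ and its first two derivatives in $u_1$ equal $\Pi(\Phi)$, $\Pi'(\Phi)$ and $\Pi''(\Phi)$ up to $O(N^{-4})$. The remaining terms of \eqref{eq:comp} are estimated by \eqref{eq:Dbound} and \eqref{eq:c2}. We get
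\begin{equation}\label{eq:second}
\E_P\Phi=\Pi(\Phi)+c_1\Pi'(\Phi)+c_{11}\Pi''(\Phi)+O_\prec\big((K_1/r)^3\big).
\end{equation}

Apply this with $K=1$ to $x_1-x_0$, smoothly truncated at $N^\eta$. Up to negligible errors, $\Pi$, $\Pi'$ and $\Pi''$ give it the values $1$, $1$ and $0$. So the mean gap is $b=1+c_1+O_\prec(N^{4\eta}r^{-3})$. Now apply \eqref{eq:second} to $\Phi(\cdot/b)$, and expand in $1/b-1$ using Lemmas \ref{lem:smooth} and \ref{lem:limit}. The term $c_1\Pi'(\Phi)$ cancels, and the new errors are $O_\prec(N^{4\eta}(K_1/r)^3)$. Since $\eta$ is arbitrarily small, Theorem \ref{thm:single} follows.

For the corollary let $P$ be the circular ensemble with $N$ points. By rotation invariance $\E_P\wt\Phi=\Pi^{(N)}(\Phi)$, up to a negligible error, so \eqref{eq:atE} is the required expansion. Here $\Gamma(t,t')=\mathrm{const}+(t-t')^2/(6\beta)+O((t-t')^4)$. The argument for \eqref{eq:c2} therefore applies to the coefficients $\wt c_\gamma$ with $\sigma=1$. By \eqref{eq:palm},
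\[
\Pi^{(N)}=(1+b_0)\Pi+b_1\Pi'-\frac1{6\beta N^2}\Pi''+O_\prec\big((K_1/r)^3\big)
\]
for some numbers $b_0,b_1$ independent of $K$. Both $\Pi^{(N)}$ and $\Pi$ have mass one and mean gap one. This forces $b_0,b_1\prec N^{4\eta}r^{-3}$, and completes the proof. \qed

\end{document}
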